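\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[prop]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ham}{\mathcal{H}am}
\newcommand{\HFl}{HF^{\mathrm{loc}}}
\DeclareMathOperator{\ind}{ind}
\numberwithin{equation}{section}

\title[A sharp degenerate Arnol'd inequality]{A sharp degenerate Arnol'd inequality\\ for monotone Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
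We prove a lower bound for the number of possibly degenerate intersection points of a wide monotone Lagrangian with any of its Hamiltonian images. No bound on the spectral norm and no knowledge of holomorphic disks is needed. For Lagrangians of maximal cup-length the bound is optimal in every dimension $n\geq3$ and for every minimal Maslov number. It follows that the degenerate homological Arnol'd conjecture holds for all monotone $n$-dimensional Lagrangians of minimal Maslov number $N$ if and only if $N\geq 2n-1$. We also show that a Hamiltonian diffeomorphism of any closed monotone $2n$-manifold of minimal Chern number $N$ has more than $\min\{n,N/3\}$ fixed points, and that it may have fewer than $N$ even when $N\le n$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $L$ be a closed connected Lagrangian submanifold of a closed symplectic manifold $(M^{2n},\omega)$. This paper is about the number
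\[
i(L)=\min\big\{\sharp\big(L\cap\varphi(L)\big):\varphi\in\ham(M,\omega)\big\},
\]
where intersection points are counted as a set and need not be transverse. Arnol'd \cite{Ar} predicted that such points behave like the critical points of a function on $L$. By Ljusternik--Schnirelman theory this suggests the lower bound $cl(L)$, the cup-length. Here $cl(L)-1$ is the largest number of classes in $H_{*<n}(L,\Z_2)$ with non-zero intersection product.

Floer \cite{Fl2} and Hofer \cite{Ho} proved that $i(L)\geq cl(L)$ when $\omega$ vanishes on $\pi_2(M,L)$, and Givental \cite{Gi} proved it for $\R P^n\subset\C P^n$. Gong \cite{Go1} developed a Ljusternik--Schnirelman theory for monotone Lagrangians. He used it to treat four families with small spectral norm, as evidence for the following statement.

\begin{conj}[{\cite[Conjecture 2]{Go1}}]\label{conj}
Every non-displaceable monotone Lagrangian satisfies $i(L)\geq cl(L)$.
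\end{conj}

The conjecture is now known to fail. The degenerate Arnol'd conjecture for fixed points was disproved in \cite{OAI,Ji}, with further examples in \cite{BK,JY}. Gong \cite{Go2} found Hamiltonian images of the Clifford tori in $S^2\times S^2$ and $\C P^2$ with only two intersection points. By contrast, the transverse Arnol'd--Givental conjecture is a theorem \cite{BSWX}.

This leaves the question of what is true in general. The lower bounds in \cite{Fl3,Sc,Go1} need either a small Hofer or spectral norm, or particular non-zero quantum products. Our aim is a bound that needs neither, together with a proof that it cannot be improved. We first describe the exact range of Maslov numbers in which the conjecture survives.

\begin{thm}\label{thm:threshold}
Let $n\geq3$ and $N\geq2$. Conjecture~\ref{conj} holds for all Lagrangians of dimension $n$ and minimal Maslov number $N$ if and only if $N\geq 2n-1$.
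\end{thm}

Below this threshold the cup-length is replaced by the function
\begin{equation}\label{e:rho}
\rho(n,N)=\min\big\{r\geq1:\ (N-r)\lfloor n/r\rfloor\leq n-2\big\}.
\end{equation}

\begin{thm}\label{thm:sharp}
Let $n\geq3$ and $2\leq N\leq 2n-2$.
\begin{enumerate}
\item[(a)] Every wide monotone Lagrangian $L^n$ with minimal Maslov number $N$ and $cl(L)=n+1$ satisfies $i(L)\geq\rho(n,N)$.
\item[(b)] There is such a Lagrangian with $i(L)=\rho(n,N)$. It is the whole fixed-point set of an antisymplectic involution, and it is a torus when $N$ is even.
\end{enumerate}
\end{thm}

For $n=6$, where the conjecture predicts $7$ points, the optimal bound is as follows.
\[
\begin{array}{c|cccccccccc}
N&2&3&4&5&6&7&8&9&10&\geq 11\\ \hline
\rho(6,N)&2&2&3&3&4&4&4&5&6&7
\end{array}
\]
For fixed $N$ and large $n$, the number $\rho(n,N)$ equals $\lceil N/2\rceil$ or $\lfloor N/2\rfloor+1$. The same function bounds the number of Hamiltonian fixed points, with no assumption on the topology or the quantum homology.

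\begin{thm}\label{thm:ham}
Let $M^{2n}$, $n\geq 2$, be a closed monotone symplectic manifold with minimal Chern number $N$. Every Hamiltonian diffeomorphism of $M$ has at least $\rho(n,N)$ fixed points. In particular it has more than $\min\{n,N/3\}$ of them.
\end{thm}

The stronger bound $N$ holds when some degree two class is not nilpotent in quantum cohomology \cite{Sc}. Blakey and Krutowski \cite{BK} remark that this covers all monotone manifolds known to them. It does not hold in general: Example~\ref{ex:sym} is a monotone $26$-manifold with $N=10$ on which the least number of fixed points is exactly $9$.

\subsection{Notations and conventions}\label{subsec:notation}
Ambient manifolds and Lagrangians are closed and connected unless stated otherwise. As in \cite{Go1}, $L$ is \emph{monotone} if $\omega=\kappa\mu$ on $\pi_2(M,L)$ for some $\kappa>0$, where $\mu$ is the Maslov class. We write $N_L$ for the positive generator of $\mu(\pi_2(M,L))$, assume $2\le N_L<\infty$, and put $A_L=\kappa N_L$. Likewise $M$ is \emph{monotone} if $\omega$ is a positive multiple of $c_1\neq0$ on $\pi_2(M)$.

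Coefficients are in $\Z_2$, except in the proof of Theorem~\ref{thm:ham}. Let $\Lambda=\Z_2[t^{-1},t]]$ with $\deg t=-N_L$, and let $(QH(L),\circ)$ be the Lagrangian quantum homology over $\Lambda$. The Lagrangian is \emph{wide} if $\dim_\Lambda QH(L)=\dim H_*(L)$. Wide Lagrangians are non-displaceable, and $L$ is wide whenever $N_L\geq n+2$; see \cite{Oh,BC}. The \emph{codimension} of a class $u\in H_p(L)$ is $e(u)=n-p$. When $L$ is wide, the classes of codimension less than $N_L$ embed canonically in $QH(L)$ \cite[Proposition 4.5.1]{BC}.

We record three properties of $\rho$, for $n\geq2$. Both $r=N$ and $r=n+1$ satisfy the inequality in \eqref{e:rho}, so
\begin{equation}\label{e:rho1}
\rho(n,N)\leq\min\{N,n+1\}.
\end{equation}
If $r\leq n$ and $q=\lfloor n/r\rfloor$, that inequality reads $N\leq r+(n-2)/q$. The right side is at most $2n-2$, with equality for $r=n$. It is also less than $3r$, since $n<(q+1)r$. Therefore
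\begin{equation}\label{e:rho2}
\rho(n,N)=n+1\iff N\geq 2n-1,\qquad\qquad \rho(n,N)>\min\{n,N/3\}.
\end{equation}

\subsection{Main results}\label{subsec:main}
Theorems~\ref{thm:threshold} and~\ref{thm:sharp} follow from a rigidity statement and a flexibility statement in which the same constant $n-2$ appears.

\subsubsection{The intersection inequality}

\begin{df}
Let $L$ be wide. A sequence $u_1,\dots,u_k$ of homogeneous classes in $H_*(L)$ of positive codimension is \emph{essential} if one of the following holds:
\begin{itemize}
\item $u_1\cap\dots\cap u_k\neq0$;
\item $e(u_j)<N_L$ for all $j$, and $u_1\circ\dots\circ u_k\neq0$.
\end{itemize}
\end{df}

\begin{thm}\label{thm:ineq}
Let $L^n$, $n\geq2$, be a wide monotone Lagrangian. Suppose that $L\cap\varphi(L)$ consists of $r<\infty$ points for some $\varphi\in\ham(M,\omega)$. Then for every $q\geq1$ and every essential sequence of length $qr$,
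\[
e(u_1)+\dots+e(u_{qr})\ \geq\ qN_L-(n-2).
\]
\end{thm}

Classical products give a bound for every value of the cup-length.

\begin{cor}\label{cor:cup}
In the setting of Theorem~\ref{thm:ineq}, write $cl(L)-1=qr+s$ with $0\leq s<r$. Then $qN_L+s\leq 2n-2$.
\end{cor}

Quantum products give back the earlier bounds.

\begin{example}
Suppose that $v_1\circ\dots\circ v_l=t^\nu[L]$ with $0<e(v_j)<N_L$, so that $\sum e(v_j)=\nu N_L$. Repeat this sequence $mr$ times and take $q=ml$. Theorem~\ref{thm:ineq} gives $mr\nu N_L\geq mlN_L-(n-2)$. Letting $m\to\infty$ we get $r\geq l/\nu$, which is \cite[Theorem 7]{Go1}. This includes Givental's bound $n+1$ for $\R P^n$ and Gong's bound $2$ for the Clifford torus.
\end{example}

\subsubsection{Merging intersection points}
Let $x,y$ be transverse intersection points of two Lagrangians $L_0,L_1$. A \emph{strip} from $x$ to $y$ is a map $u:[0,1]^2\to M$ with $u(0,\cdot)=x$, $u(1,\cdot)=y$ and $u(\cdot,j)\subset L_j$ for $j=0,1$. It has an area $\omega(u)$ and a Maslov--Viterbo index $\mu(u)$; see Section~\ref{subsec:strips}.

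\begin{thm}\label{thm:merge}
Let $L_0,L_1$ be Lagrangians in $M^{2n}$, $n\geq3$, with finite intersection. Let $x_1,\dots,x_m$ be distinct transverse intersection points, and let $i_1,\dots,i_m\in\{1,\dots,n-1\}$. Suppose that for each $v<m$ there is a strip $u_v$ from $x_v$ to $x_{v+1}$ with
\[
\omega(u_v)=0,\qquad \mu(u_v)=i_v-i_{v+1}.
\]
Put $R=(L_0\cap L_1)\setminus\{x_1,\dots,x_m\}$. Then there is a Hamiltonian vanishing near $R$ whose time-one map $\psi$ satisfies $L_0\cap\psi(L_1)=R\cup\{\text{one point}\}$.
\end{thm}

Monotonicity is not assumed here. In fact Theorem~\ref{thm:merge} shows how little remains without it.

\begin{cor}\label{cor:dense}
Let $L^n$, $n\geq3$, be a Lagrangian for which the areas of the disks of Maslov index zero are dense in $\R$. Then $i(L)\leq2$. If in addition some disk has Maslov index in $[1,n-1]$, then $i(L)\leq1$.
\end{cor}

\subsubsection{Relation to earlier work}
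The strict Ljusternik--Schnirelman inequalities that we use are due to Gong \cite{Go1} and to Ginzburg and G\"urel \cite{GG}. The idea of separating the cappings of one orbit by their indices goes back to L\^e and Ono \cite{LO}, who applied it to negatively monotone manifolds. What is added in Theorem~\ref{thm:ineq} is the accumulation of the index shift over all the times that one point carries a spectral invariant.

Takens \cite{Ta} merged critical points of a function lying on one level. Collapsing an invariant tree is the method of Buhovsky, Humili\`ere and Seyfaddini \cite{BHS} for Hamiltonian homeomorphisms. Smooth merging of Hamiltonian fixed points is due to Jiao \cite{Ji} and to Jiao and Yuan \cite{JY}; according to \cite{BK}, such a strategy is also being developed by Abouzaid and Shelukhin. Theorem~\ref{thm:merge} and Corollary~\ref{cor:dense} are Lagrangian counterparts of \cite[Proposition 2.8 and Theorem 1.1]{JY}, and the appendix follows \cite[Lemma 2.7]{JY}. The small-period criterion of \cite{JY} needs a sphere of Chern number zero and positive area, so it does not apply in the monotone case.

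\subsection{Organization of the paper}
Section~\ref{sec:pre} collects the facts we use about spectral invariants, local Floer homology and strips. Section~\ref{sec:ineq} proves Theorem~\ref{thm:ineq}, and Section~\ref{sec:merge} proves Theorem~\ref{thm:merge}. Section~\ref{sec:sharp} constructs the extremal examples and proves Theorems~\ref{thm:threshold} and~\ref{thm:sharp}. Section~\ref{sec:ham} treats fixed points. The appendix contains a lemma on moving arcs by Hamiltonian isotopies.

\section{Preliminaries}\label{sec:pre}

\subsection{Lagrangian quantum homology and spectral invariants}
Let $L$ be wide and monotone. We follow the conventions of \cite{BC,LZ,Go1}.

\begin{lem}\label{lem:classical}
If $0<e(u_j)<N_L$ for all $j$ and $u_1\cap\dots\cap u_k\neq0$, then $u_1\circ\dots\circ u_k\neq0$.
\end{lem}

\begin{proof}
The pearl complex and its product are defined over $\Z_2[t]$. Modulo $t$ they reduce to the Morse complex and the intersection product. Let $Q^+$ be the homology over $\Z_2[t]$. By the universal coefficient theorem, $\dim H_*(L)$ is the rank of $Q^+$ plus twice the number of its cyclic torsion summands. Since $L$ is wide, $Q^+$ is torsion free, so it injects into $QH(L)$.

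The canonical image of $u_j$ is represented by a Morse cycle for $u_j$, and so lies in $Q^+$. The product of these images reduces to $u_1\cap\dots\cap u_k$ modulo $t$. Hence it is non-zero.
\end{proof}

For a non-degenerate Hamiltonian $H$, the Floer complex of $(L,H)$ is generated by capped chords. It is filtered by action and graded so that the PSS isomorphism from $QH(L)$ preserves degrees. Any two cappings of one chord differ by a power of $t$, and multiplication by $t$ lowers the action by $A_L$ and the degree by $N_L$.

The spectral invariant $\ell(\alpha,H)\in\R$ of a non-zero class $\alpha$ is the infimum of the levels $a$ such that $\alpha$ comes from $HF^{<a}$. It extends continuously to all $H$. We need the following case of Gong's inequality.

\begin{prop}[{\cite[Theorem 3]{Go1}}]\label{prop:LS}
Suppose that $L\cap\varphi_H(L)$ is finite. Let $u\in H_*(L)$ satisfy $0<e(u)<N_L$, and let $\beta\in QH(L)$ satisfy $u\circ\beta\neq0$. Then $\ell(u\circ\beta,H)<\ell(\beta,H)$.
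\end{prop}

\subsection{Local Floer homology}\label{subsec:local}
Suppose that $L\cap\varphi_H(L)$ is finite. Choose disjoint small balls around its points and perturb $H$ slightly to a non-degenerate $H'$. A holomorphic strip between $L$ and $\varphi_{H'}(L)$ that leaves one of the balls has area bounded below, independently of the perturbation. So the generators into which a capped chord $\tilde x$ of $H$ splits form a complex, whose differential counts the strips staying in the ball. Its homology is the local Floer homology $\HFl_*(\tilde x)$. It has the following standard properties; see \cite{Fl3,Po} and \cite[Section 3]{Gin}.

\begin{enumerate}
\item[(LF1)] $\HFl_*(t\tilde x)=\HFl_{*+N_L}(\tilde x)$.
\item[(LF2)] Let $a\in\R$. If $\varepsilon>0$ is small and $H'$ is close enough to $H$, then $HF_*^{(a-\varepsilon,a+\varepsilon)}(H')$ is the direct sum of the groups $\HFl_*(\tilde x)$ over the capped chords of $H$ of action $a$.
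\item[(LF3)] Choose a Darboux chart at the intersection point in which $L=\R^n$ and $\varphi_H(L)$ is the graph of $df$. Up to a shift of degree, $\HFl_*(\tilde x)$ is the local Morse homology of $\pm f$ at its isolated critical point.
\end{enumerate}

The chart in (LF3) exists because any two Lagrangian subspaces have a common Lagrangian complement. The isomorphism comes from deforming $f$ to $sf$ with $s>0$ small, which keeps the intersection point uniformly isolated, and then applying \cite{Fl1}. The sign depends on conventions and plays no role.

Consider an isolated critical point of Morse index $k$ and nullity $\nu$. By \cite[Corollary 8.4]{MW}, its local Morse homology over a field
\begin{equation}\label{e:window}
\text{is supported in }\{k\},\ \text{ in }\{k+\nu\},\ \text{ or in }[k+1,\,k+\nu-1].
\end{equation}

\begin{lem}\label{lem:carrier}
Let $n\ge2$ and suppose that $L\cap\varphi_H(L)$ is finite.
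\begin{enumerate}
\item[(a)] For each non-zero homogeneous $\alpha\in QH(L)$ there is a capped chord $\tilde x$ of action $\ell(\alpha,H)$ with $\HFl_{\deg\alpha}(\tilde x)\neq0$.
\item[(b)] If $\HFl_p(\tilde x)\neq0$ and $\HFl_{p'}(\tilde x)\neq0$, then $|p-p'|\leq n-2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $a=\ell(\alpha,H)$. Choose $\varepsilon$ and $H'$ as in (LF2), with $|\ell(\alpha,H')-a|<\varepsilon$. Then $\alpha$ comes from $HF^{<a+\varepsilon}(H')$ but not from $HF^{<a-\varepsilon}(H')$. The long exact sequence gives $HF^{(a-\varepsilon,a+\varepsilon)}_{\deg\alpha}(H')\neq0$, and (a) follows from (LF2). Part (b) follows from (LF3) and \eqref{e:window}, because $\nu\leq n$.
\end{proof}

\subsection{Strips}\label{subsec:strips}
We refer to \cite{Vi} for the index of a strip. With the appropriate orientation of the square, the area and the index have the following properties.

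\begin{enumerate}
\item[(S1)] Let $L_1$ be the graph of $df$ over $L_0$, and let $\gamma$ be a path between non-degenerate critical points $x$ and $y$ of $f$. The strip $(s,t)\mapsto t\,df(\gamma(s))$ has area $f(x)-f(y)$ and index $\ind x-\ind y$.
\item[(S2)] Gluing a disk $B\in\pi_2(M,L_0)$ to a strip adds $\omega(B)$ to its area and $\mu(B)$ to its index.
\item[(S3)] Let $u$ and $u'$ be strips for $(L_0,L_1)$ and $(L_0,L_1')$ with the same boundary path on $L_0$, where $L_1=L_1'$ near the two corners. Gluing them along this path gives a homotopy from $u(\cdot,1)$ to $u'(\cdot,1)$. If $\mu(u)=\mu(u')$, this homotopy is covered by a homotopy of fields of Lagrangian planes from $TL_1$ to $TL_1'$, fixed at the corners.
\end{enumerate}

For (S3), trivialize $TM$ over the glued disk. Up to sign, $\mu(u)-\mu(u')$ is the Maslov index of the loop of planes along its boundary, and a loop of Maslov index zero is contractible.

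\section{Proof of the intersection inequality}\label{sec:ineq}

\subsection{Proof of Theorem~\ref{thm:ineq}}
Write $\varphi=\varphi_H$ and $k=qr$. Note that $r\geq1$, since $L$ is wide.

\smallskip
\noindent\textbf{Case 1: all $e(u_j)<N_L$.}
By Lemma~\ref{lem:classical} the quantum product of the sequence is non-zero. So the classes
\[
\beta_0=[L],\qquad \beta_j=u_{k-j+1}\circ\beta_{j-1}\quad(1\leq j\leq k)
\]
are non-zero. Their degrees decrease with $j$, and $\deg\beta_0-\deg\beta_k=\sum e(u_j)$. By Proposition~\ref{prop:LS},
\[
\ell(\beta_0,H)>\ell(\beta_1,H)>\dots>\ell(\beta_k,H).
\]

Let $\tilde x_j$ be a capped chord given by Lemma~\ref{lem:carrier}(a) for $\beta_j$. There are $qr+1$ indices $j$ and at most $r$ chords. Hence there are $j_0<j_1<\dots<j_q$ such that $\tilde x_{j_0},\dots,\tilde x_{j_q}$ are cappings of a single chord. Their actions strictly decrease and differ by multiples of $A_L$. Therefore
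\[
\tilde x_{j_q}=t^d\,\tilde x_{j_0}\quad\text{with } d\geq q.
\]
By (LF1), the group $\HFl_*(\tilde x_{j_0})$ is non-zero in the degrees $\deg\beta_{j_0}$ and $\deg\beta_{j_q}+dN_L$. Lemma~\ref{lem:carrier}(b) now gives
\[
n-2\ \geq\ dN_L-(\deg\beta_{j_0}-\deg\beta_{j_q})\ \geq\ qN_L-\sum_je(u_j).
\]

\smallskip
\noindent\textbf{Case 2: exactly $b\geq1$ of the classes have codimension at least $N_L$.}
In this case the intersection product of the sequence is non-zero. If $b\geq q$, then $\sum e(u_j)\geq qN_L$ and we are done. Otherwise choose $(q-b)r$ of the remaining $qr-b$ classes. They form an essential sequence, so by Case 1 their codimensions add up to at least $(q-b)N_L-(n-2)$. The $b$ classes of large codimension contribute at least $bN_L$ more. \qed

\subsection{Proof of Corollary~\ref{cor:cup}}
If $q=0$, then $s\leq n\leq 2n-2$. Let $q\geq1$, and take $qr+s$ classes of positive codimension with non-zero intersection product. Their total codimension is at most $n$, so the first $qr$ of them have total codimension at most $n-s$. By Theorem~\ref{thm:ineq}, $n-s\geq qN_L-(n-2)$. \qed

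\section{Proof of the merging theorem}\label{sec:merge}

We may assume that $m\geq2$. The plan is to make $L_1$ the graph of an explicit function near an arc through $x_1,\dots,x_m$, and then to change that function. The isotopies in Steps 2 and 3 have compact support in $M\setminus L_0$, so they leave $L_0\cap L_1$ unchanged.

\medskip
\noindent\textbf{Step 1. The model.}
Use coordinates $(s,y,w)\in\R\times\R\times\R^{n-2}=\R^n$. Put $I=[1,m]\times\{0\}$ and $p_v=(v,0,0)$. Let
\begin{equation}\label{e:g}
g(s,y,w)=a(s)\,y+Q_s(w).
\end{equation}
Here $a$ is a smooth function which equals $(-1)^v(s-v)$ near $v=1,\dots,m$ and has no other zeros. The quadratic forms $Q_s$ depend smoothly on $s$, and near $s=v$ they are constant and non-degenerate of index $i_v-1$. Such forms exist because $0\leq i_v-1\leq n-2$.

At a critical point of $g$ we have $a(s)=0$, and then $w=0$ and $y=0$. So the critical points are $p_1,\dots,p_m$, and $p_v$ is non-degenerate of index $i_v$. Let $\Gamma\subset T^*\R^n$ be the graph of $dg$, let $\sigma\subset\Gamma$ be its part over $I$, and let
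\[
W=\{(x,\,t\,dg(x)):x\in I,\ 0\leq t\leq1\}.
\]
The set $W$ is a chain of $m-1$ strips. Since $g=0$ on $I$, property (S1) shows that the $v$-th strip has area $0$ and index $i_v-i_{v+1}$, just as $u_v$ does.

Since $n\geq3$, we can deform the strips $u_v$ so that their boundary paths on $L_0$ form one smooth embedded arc disjoint from $R$. Choose a chart of $L_0$ along this arc and disjoint from $R$, in which the arc is $I$ and $x_v$ is $p_v$. By Weinstein's theorem it extends to a symplectic embedding $\Psi:\cN\to M$ of a neighborhood $\cN$ of $I$ in $T^*\R^n$, such that $\Psi^{-1}(L_0)$ is the zero section.

We may assume that $\Psi^{-1}(L_1)=\Gamma$ near each $p_v$. Indeed, both germs are transverse to the zero section. So they have the form $\{(p_v+dS(\xi),\xi)\}$ and $\{(p_v+dS'(\xi),\xi)\}$, where $S$ and $S'$ vanish to second order at $\xi=0$. The flow of $\pm(S-S')(\xi)$, cut off near $p_v$, fixes the zero section pointwise and carries one germ to the other. We compose $\Psi$ with this flow.

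These choices depend only on the germs of $a$ at its zeros. We now take $a$ so small on $[1,m]$ that $W\subset\cN$.

\medskip
\noindent\textbf{Step 2. Making $L_1$ agree with $\Psi(\Gamma)$ near $\Psi(\sigma)$.}
Let $\Sigma=\sigma\setminus\{p_1,\dots,p_m\}$. This is a union of $m-1$ open arcs, and $\Psi$ embeds it properly in $M\setminus L_0$. Deform the boundary paths of the strips $u_v$ on $L_1$ so that together they give a proper embedding $\tau:\Sigma\to L_1\setminus L_0$ which agrees with $\Psi$ near the ends.

Apply (S3) to $u_v$ and the $v$-th strip of $\Psi(W)$. We obtain a homotopy from $\Psi|_\Sigma$ to $\tau$ which sweeps out zero area over each arc. It is covered by a homotopy of Lagrangian planes from $d\Psi(T\Gamma)$ to $TL_1$. We may take both homotopies to be stationary near the ends. Since $L_0$ has codimension at least $3$, we may also assume that they take place over $M\setminus L_0$.

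Sending a symplectic isomorphism $T_z(T^*\R^n)\to T_xM$ to the image of $T_z\Gamma$ defines a fibration over the bundle of Lagrangian planes. By homotopy lifting, $d\Psi|_\Sigma$ deforms over our homotopy, relative to the ends, to a symplectic bundle map $\Phi$ over $\tau$ with $\Phi(T\Gamma)=TL_1$. Because $\pi_1(S^{n-1})=0$, we can deform $\Phi$ further, through maps of the same kind, until $\Phi|_{T\Sigma}=d\tau$.

Extend $\tau$ to an embedding into $L_1$ of a neighborhood of $\Sigma$ in $\Gamma$, with differential $\Phi|_{T\Gamma}$ along $\Sigma$ and equal to $\Psi$ near the ends. By Weinstein's theorem, extend this to a symplectic embedding $F_0$ of a neighborhood of $\Sigma$ in $T^*\R^n$, again equal to $\Psi$ near the ends. Symplectic isomorphisms with a given restriction to a Lagrangian subspace form a contractible set, so $dF_0|_\Sigma$ is homotopic to $\Phi$ relative to the ends.

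Lemma~\ref{lem:transport} therefore applies to $F_0$ and $F_1=\Psi$ in $X=M\setminus L_0$. It gives a Hamiltonian diffeomorphism $\theta$, generated with compact support in $M\setminus L_0$, such that $\theta\circ F_0=\Psi$ near $\Sigma$. Replace $L_1$ by $\theta(L_1)$. The new $L_1$ contains a neighborhood of $\Psi(\sigma)$ in $\Psi(\Gamma)$. As it is embedded, it coincides with $\Psi(\Gamma)$ near $\Psi(\sigma)$.

\medskip
\noindent\textbf{Step 3. Clearing the strips.}
We have $\Gamma\cap W=\sigma$, and $L_1$ meets $\Psi(I)$ only at the points $x_v$. So the points of $L_1\cap\Psi(W)$ outside $\Psi(\sigma)$ form a compact subset of the interior of the strips. Since $n+2<2n$, a small Hamiltonian perturbation supported away from $L_0\cup\Psi(\sigma)$ removes them. After shrinking $\cN$ to a smaller neighborhood of $W$, we have
\begin{equation}\label{e:chart}
\Psi^{-1}(L_0)=\R^n\cap\cN,\qquad \Psi^{-1}(L_1)=\Gamma\cap\cN.
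\end{equation}

\medskip
\noindent\textbf{Step 4. Changing the function.}
The neighborhood $\cN$ may be very thin. The next lemma shows that this does not matter.

\begin{lem}\label{lem:collapse}
For every neighborhood $\cN$ of $W$ there are a compact neighborhood $K$ of $I$ and a smooth function $g_2$ on $\R^n$ with the following properties.
\begin{enumerate}
\item[(i)] The support of $g_2-g$ lies in the interior of $K$.
\item[(ii)] The function $g_2$ has exactly one critical point, and it lies in $K$.
\item[(iii)] For $0\leq t\leq1$, the graph of $d\big((1-t)g+tg_2\big)$ over $K$ lies in $\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
We first make all of $I$ critical, and then collapse $I$ to a point.

Choose a smooth convex function $h\geq0$ on $\R$, with bounded second derivative, which vanishes exactly on $[1,m]$. Put
\[
D=\big(h(s)+y^2+|w|^2\big)^{1/2}.
\]
Since $|h'|^2\leq 2h\sup h''$, there is $C\geq1$ with $|g|\leq CD$ and $|dD|\leq C$ on $\{0<D\leq1\}$. Fix $\delta\in(0,1)$ so small that $\cN$ contains
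\[
\cN_\delta=\big\{(x,\xi):D(x)\leq\delta,\ \ |\xi-t\,dg(x)|\leq C^2\delta\text{ for some }t\in[0,1]\big\},
\]
and let $K=\{D\leq\delta\}$. The fibers of $\cN_\delta$ are convex and contain $dg$. So for (iii) it suffices to have $dg_2\in\cN_\delta$ over $K$.

\emph{Making $I$ critical.} Choose smooth non-decreasing functions $\chi_0,\chi_1:[0,\infty)\to[0,1]$, both equal to $1$ on $[\delta/2,\infty)$, as follows. The function $\chi_0$ vanishes on some interval $[0,\delta_1]$ and satisfies $t\chi_0'(t)\leq\delta/2$; this is possible because $\int_0 dt/t$ diverges. The function $\chi_1$ is positive on $(0,\infty)$ and vanishes to infinite order at $0$. Set
\[
\chi=(1-\varepsilon)\chi_0+\varepsilon\chi_1,\qquad g_1=\chi(D)\,g.
\]
The function $g_1$ is smooth, and each of its derivatives is $O(D^j)$ near $I$ for every $j$. For small $\varepsilon>0$ we have $t\chi'(t)\leq\delta$, and hence
\[
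|dg_1-\chi(D)\,dg|=|g|\,\chi'(D)\,|dD|\leq C^2\delta.
\]
Thus $dg_1\in\cN_\delta$ over $K$.

We claim that $g_1$ has no critical point outside $I$. The vector field $E=2y\,\partial_y+w\cdot\partial_w$ satisfies $Eg=2g$ and $ED\geq0$. Outside $I$ we have $\chi(D)>0$ and
\[
Eg_1=\big(2\chi(D)+\chi'(D)\,ED\big)\,g .
\]
So $g=0$ at a critical point of $g_1$. But there $dg_1=\chi(D)\,dg$, which is non-zero outside $I$. This proves the claim.

\emph{Collapsing $I$.} Write $z=(y,w)$. Choose a smooth function $b_0:\R^n\to[0,1]$ which equals $D^2$ near $I$, is positive outside $I$, and equals $1$ where $D\geq\delta_1/2$. Choose $\zeta(s)\geq0$ of integral $1$ with compact support in $\{0<h<\delta_1^2/4\}$. Define
\[
b(s,z)=b_0(s,z)+\zeta(s)\int_\R\big(1-b_0(s',z)\big)\,ds',
\qquad
c(s,z)=\Big(s+\int_{-\infty}^s\big(b(s',z)-1\big)\,ds',\ z\Big).
\]
The function $b-1$ has integral zero on each line $z=\mathrm{const}$, and the sublevel sets of $h$ are intervals. So $c$ is the identity outside a compact subset of $\{D<\delta_1\}$. Its Jacobian is $b$. It therefore maps $I$ to a point $o$, and it maps $\R^n\setminus I$ diffeomorphically onto $\R^n\setminus\{o\}$. Note that $c$ does not depend on $\varepsilon$.

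Put $g_2=g_1\circ c^{-1}$ outside $o$, and $g_2(o)=0$. A derivative of $g_2$ at $c(x)$ is a finite sum of terms, each a derivative of $g_1$ at $x$ times a locally bounded function times a power of $1/b(x)$. Since $b=D^2$ near $I$, all derivatives of $g_2$ tend to $0$ at $o$. So $g_2$ is smooth, and $o$ is its only critical point.

Outside $\{D<\delta_1\}$ we have $g_2=g_1$. On $\{D\leq\delta_1\}$ the function $g_2$ is $\varepsilon$ times a smooth function independent of $\varepsilon$, so $|dg_2|\leq C^2\delta$ there for small $\varepsilon$. Hence $dg_2\in\cN_\delta$ over $K$.
\end{proof}

To finish the proof of Theorem~\ref{thm:merge}, replace the part $\Psi(\Gamma|_K)$ of $L_1$ by the image under $\Psi$ of the graph in Lemma~\ref{lem:collapse}(iii). By \eqref{e:chart} this is an isotopy of embedded Lagrangians. It is exact, with a primitive $\pm(g_2-g)$ supported in the moving part, and the moving part stays away from $R$. So the isotopy is generated by a Hamiltonian vanishing near $R$. At $t=1$ the intersection with $L_0$ is $R\cup\{\Psi(o)\}$. \qed

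\section{Proofs of Theorems~\ref{thm:threshold} and~\ref{thm:sharp}}\label{sec:sharp}

\subsection{Lagrangians with small periods}
Theorem~\ref{thm:merge} can be applied to several disjoint groups of points in turn. Indeed, a strip between two points of $R$ extends by the trace of its $L_1$-boundary under the isotopy. This changes neither its index nor its area, because the Hamiltonian vanishes near both corners. Note also that only the differences of the integers $i_v$ matter. So it is enough that any two of them differ by at most $n-2$.

\begin{prop}\label{prop:small}
Let $L^n$ be a closed connected manifold with $n\geq3$, let $V$ be a closed disk bundle in $T^*L$, and let $N\geq2$. There is $A_0>0$ with the following property. Suppose that $V$ embeds symplectically in $M$, so that $L$ is monotone with $N_L=N$ and $A_L<A_0$. Then $L$ is wide and $i(L)\leq\rho(n,N)$.
\end{prop}

\begin{proof}
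Fix a compatible almost complex structure on $V$, and consider structures on $M$ which are close to it on $V$. A non-constant holomorphic disk with boundary on $L$ must leave $V$, since $L$ is exact in $V$. By the monotonicity lemma its area is at least some $\hbar>0$ independent of $M$. The disks counted by the pearl differential have Maslov index at most $n+1$, and hence area at most $(n+1)A_L$. If this is less than $\hbar$, the pearl differential is the Morse differential, and $L$ is wide.

Let $r=\rho(n,N)$, so that $r\leq N$ by \eqref{e:rho1}. Fix a Morse function $f$ on $L$ with $f(x)=\ind x$ at each critical point. For small $A_L$, the graph $L_1$ of $(A_L/r)\,df$ lies in the interior of $V$ and is a Hamiltonian image of $L$.

Group the critical points by their index modulo $r$. In the group with residue $j\in\{0,\dots,r-1\}$, write $\ind x=j+rt_x$ with $0\leq t_x\leq\lfloor n/r\rfloor$, and put $i_x=(r-N)t_x$. By (S1) there is a strip from $x$ to $y$ of area $(t_x-t_y)A_L$ and index $r(t_x-t_y)$. Glue to it a disk of Maslov index $(t_y-t_x)N$, which has area $(t_y-t_x)A_L$. By (S2) the result has area $0$ and index $i_x-i_y$. Moreover
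\[
|i_x-i_y|\leq(N-r)\lfloor n/r\rfloor\leq n-2 .
\]
By Theorem~\ref{thm:merge} each group can be merged into one point, so $i(L)\leq r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Let $G\subset\R$ be the group of areas of the disks of Maslov index zero, and let $f$ be a small Morse function on $L$. We assign a disk class $B_x$ to each critical point $x$ and put $i_x=\ind x-\mu(B_x)$.

For the first claim take $B_x=0$, and use the two groups $\{\ind\leq1\}$ and $\{\ind\geq2\}$. For the second claim take $B_x$ to be a multiple of the given disk such that $0\leq i_x\leq n-2$, and use one group.

Since $G$ is dense, we can perturb the critical values so that $f(x)-\omega(B_x)\in G$ for all $x$. Glue $B_y$, $-B_x$ and a suitable disk of Maslov index zero to the strip in (S1). The result has area $0$ and index $i_x-i_y$. Now apply Theorem~\ref{thm:merge} to each group.
\end{proof}

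\subsection{Proof of Theorem~\ref{thm:sharp}}
For (a), let $r=i(L)$ and write $n=qr+s$ with $0\le s<r$. Corollary~\ref{cor:cup} gives $qN+s\leq2n-2$, that is, $(N-r)q\leq n-2$. Hence $r\geq\rho(n,N)$.

For (b), by (a) and Proposition~\ref{prop:small}, it suffices to construct real monotone Lagrangians with $N_L=N$ and $cl(L)=n+1$, having a fixed Weinstein neighborhood and arbitrarily small $A_L$. Let $T=\R^2/\Z^2$, with the antisymplectic involution that exchanges the two coordinates. Its fixed-point set is a single non-contractible circle $\Delta$.

\smallskip
\noindent\textbf{Even $N$.}
Write $N=2c-2$, so that $2\leq c\leq n$. Let $L=\Delta^n\subset T^n$. Choose $p\in T\setminus\Delta$, and let $Z=\{(p,\dots,p)\}\times T^{n-c}$. The symplectic submanifold $Z$, its image $Z'$ under the involution, and $L$ are pairwise disjoint.

Blow up $Z$ inside a small tubular neighborhood, so that the lines in the exceptional fibers have area $A$. Blow up $Z'$ by transporting this construction with the involution. The resulting manifold $M_A$ has an antisymplectic involution with fixed-point set $L$. For small $A$ it contains a neighborhood of $L$ independent of $A$.

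Let $\pi:M_A\to T^n$ be the blow-down map and $\mathcal E$ the exceptional divisor. For $B\in\pi_2(M_A,L)$ we have $\pi_*B\in\pi_2(T^n,L)=0$. The formulas for the symplectic class and the first Chern class of a blow-up then give
\[
\omega(B)=-A\,(\mathcal E\cdot B),\qquad\mu(B)=-(2c-2)\,(\mathcal E\cdot B).
\]
A line in an exceptional fiber has $\mathcal E\cdot B=-1$. So the torus $L$ is monotone with $N_L=N$ and $A_L=A$.

\smallskip
\noindent\textbf{Odd $N$.}
We first recall some facts about the symmetric square $S$ of a non-hyperelliptic curve $C$ of genus $g\geq4$. The Abel--Jacobi map embeds $S$ in the Jacobian. The flat form of the principal polarization thus restricts to a K\"ahler form on $S$ which vanishes on $\pi_2(S)$. Moreover $\pi_1(S)=H_1(C,\Z)$, and by \cite{Ma}
\[
H^2(S,\Z)=\Z\eta\oplus\textstyle\bigwedge^2H^1(C,\Z),\qquad c_1(S)\equiv(3-g)\,\eta\ \ \text{modulo the second summand}.
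\]
By Hopf's theorem the spherical classes form the kernel of the map from $H_2(S,\Z)$ to the second homology of the Jacobian. This kernel is the annihilator of the second summand. Hence
\begin{equation}\label{e:sym}
c_1(\pi_2(S))=(g-3)\Z .
\end{equation}

Take $g=N+3$, which is even. Let $C$ be the double of a Riemann surface $C_+$ of genus $g/2$ with one boundary circle $C_\R$. For general $C_+$ the curve $C$ is not hyperelliptic, by a count of moduli. Its conjugation induces an antisymplectic involution of $S$. The fixed-point set $P$ consists of the pairs $\{x,\bar x\}$, which form a copy of $C_+$, and the pairs of real points, which form a M\"obius band. So $P$ is a closed connected non-orientable surface.

Doubling a disk with boundary on $P$ gives a sphere. The sphere has twice the area of the disk, and its Chern number is the Maslov index of the disk. So all disks have area zero, and by \eqref{e:sym} their Maslov indices are divisible by $N$. Spheres realize the Maslov index $2N$. The core of the M\"obius band represents $\pm[C_\R]=0$ in $\pi_1(S)$, so it bounds a disk. This disk has odd Maslov index, because the core reverses orientation. Hence $\mu(\pi_2(S,P))=N\Z$.

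Let $M=S\times T^{n-2}$ with the product form $\omega_0$ and the product involution, and let $L=P\times\Delta^{n-2}$. Then $cl(L)=n+1$. Represent the Maslov class in $H^2(M,L;\R)$ by a closed form $\lambda$ vanishing near $L$. Replace $\lambda$ by its anti-invariant part, which has the same integrals over disks. For small $\varepsilon>0$, the form $\omega_0+\varepsilon\lambda$ is symplectic and anti-invariant, and it equals $\omega_0$ on a fixed neighborhood of $L$. For this form $L$ is monotone with $N_L=N$ and $A_L=\varepsilon N$. \qed

\subsection{Proof of Theorem~\ref{thm:threshold}}
Suppose that $N\geq2n-1$. Then $N\geq n+2$, so $L$ is wide. Corollary~\ref{cor:cup} forces $q=0$, which means that $r\geq cl(L)$.

Suppose that $N\leq2n-2$. The Lagrangian of Theorem~\ref{thm:sharp}(b) is wide, hence non-displaceable. By \eqref{e:rho2} it has $i(L)=\rho(n,N)\leq n<cl(L)$. \qed

\section{Hamiltonian fixed points and concluding remarks}\label{sec:ham}

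\begin{proof}[Proof of Theorem~\ref{thm:ham}]
We use Hamiltonian Floer homology over $\Q$, graded so that its isomorphism with quantum homology preserves degrees. Suppose that $\varphi_H$ has $r$ fixed points. Then $r\geq1$ by \cite{Fl3}, and by \eqref{e:rho1} we may assume that $r\leq n$. Put $q=\lfloor n/r\rfloor$.

Choose $u\in H_{2n-2}(M,\Q)$ whose $n$-th intersection power is non-zero. Its quantum powers $u^j$, for $0\leq j\leq qr$, are non-zero and have degree $2n-2j$. By \cite[Proposition 6.2]{GG}, multiplication by a class in $H_{*<2n}(M,\Q)$ strictly lowers the spectral invariants of a Hamiltonian with isolated one-periodic orbits. Properties (LF1)--(LF3) hold in this setting too \cite{Gin,GG}. Here $N_L$ is replaced by $2N$, and $f$ is a function of $2n$ variables whose nullity is $\nu=\dim\ker(d\varphi_H(x)-\mathrm{id})$.

The argument of Case 1 in Section~\ref{sec:ineq} now gives a capped orbit whose local Floer homology is non-zero in two \emph{even} degrees $p,p'$ with
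\[
p'-p\geq2qN-2qr.
\]
We claim that $p'-p\leq2n-4$. If $\nu<2n$, then \eqref{e:window} gives $p'-p\leq2n-3$, and the claim follows by parity. If $\nu=2n$, then $d\varphi_H(x)=\mathrm{id}$. The linearized flow is then a loop, and the degree shift in (LF3) is twice its Maslov index. So $p$ and $p'$ correspond to even Morse degrees. By \eqref{e:window} these degrees are equal or both lie in $[2,2n-2]$, and the claim follows.

Therefore $(N-r)q\leq n-2$, so $r\geq\rho(n,N)$. The last assertion of the theorem is \eqref{e:rho2}.
\end{proof}

Applied to the diagonal, Theorem~\ref{thm:ineq} can also be sharp for fixed points. To see this we use the following case of \cite[Propositions 2.6 and 2.8]{JY}. Let $H$ be a $C^2$-small Morse function on a closed symplectic $2n$-manifold, $n\geq3$. Suppose that its critical points are partitioned into groups and labelled by integers $j_x$ with $1\leq\ind x-2j_x\leq2n-2$. Suppose also that for any $x,y$ in one group there is a sphere of area $H(x)-H(y)$ and Chern number $j_x-j_y$. Then some Hamiltonian diffeomorphism has exactly one fixed point for each group.

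\begin{example}\label{ex:sym}
Let $S$ be the symmetric square of a non-hyperelliptic curve of genus $13$. Let $M=S\times T^{11}$, which has real dimension $26$, with the product form $\omega_0$ as in Section~\ref{sec:sharp}. Let $\lambda$ be a closed form representing $c_1(M)$. For small $\varepsilon>0$, the form $\omega_0+\varepsilon\lambda$ is symplectic and monotone. By \eqref{e:sym} it has $N=10$, and the least positive area of a sphere is $A=10\varepsilon$. We claim that the least number of fixed points of a Hamiltonian diffeomorphism is $9$.

The diagonal in $M\times M^-$ is wide and monotone, of dimension $26$ and minimal Maslov number $20$. Its cup-length is $27$, since a generator of $H^4(S,\Z)$ is a product of four classes of degree one \cite{Ma}. By Theorem~\ref{thm:sharp}(a) there are at least $\rho(26,20)=9$ fixed points.

For the upper bound take $H=(A/9)f$, where $f$ is a fixed Morse function with $f(x)=\ind x$ at each critical point. Group the critical points by their index modulo $9$, and write $\ind x=j+9t_x$ with $0\le j\le 8$ and $t_x\in\{0,1,2\}$. Put $j_x=10t_x+c_j$, where the integer $c_j$ is chosen so that $j-2c_j\in\{23,24\}$. Then
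\[
\ind x-2j_x=j-2c_j-11t_x\in[1,24].
\]
For $x,y$ in one group, a sphere of Chern number $10(t_x-t_y)$ has area $(t_x-t_y)A=H(x)-H(y)$. So the result quoted above gives a Hamiltonian diffeomorphism with $9$ fixed points.
\end{example}

We close with what is not settled here. Theorem~\ref{thm:sharp} gives the best bound in terms of $n$ and $N$, but it does not compute $i(L)$ for every $L$. Holomorphic disks can raise the minimum, as they do for $\R P^n$. We do not know how close Theorem~\ref{thm:ineq}, applied to all quantum products, comes to $i(L)$ in general. Our extremal examples have infinite fundamental group, and they are monotone on $\pi_2$ only. It remains open whether Theorem~\ref{thm:ham} is optimal, and whether either bound improves for simply connected $M$.

\appendix
\section{Hamiltonian transport of arcs}

The following lemma is a form of \cite[Lemma 2.7]{JY}. We include a proof along the same lines.

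\begin{lem}\label{lem:transport}
Let $X$ be a symplectic $2n$-manifold, not necessarily compact, with $n\geq3$. Let $\Sigma\subset\R^{2n}$ be a finite disjoint union of embedded open arcs. Let $F_0,F_1$ be symplectic embeddings into $X$ of a neighborhood of $\Sigma$, which are proper on $\Sigma$ and have the same germ outside a compact subset of $\Sigma$.

Suppose that $dF_0|_\Sigma$ and $dF_1|_\Sigma$ are joined by a compactly supported homotopy of symplectic bundle maps $\Phi_t:T\R^{2n}|_\Sigma\to TX$, whose base homotopy $\beta_t$ sweeps out zero area over each arc. Then there is a compactly supported Hamiltonian on $X$ whose time-one map $\theta$ satisfies $\theta\circ F_0=F_1$ near $\Sigma$.
\end{lem}

\begin{proof}
Make the homotopy stationary for $t$ near $0$ and $1$. By general position we may assume that each $\beta_t$ is a proper embedding. We may also assume that each arc has a stationary segment lying in a Darboux ball which the rest of the trace avoids.

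We first arrange that the area swept out by each arc up to time $t$ vanishes for every $t$. Call this area $\alpha(t)$; it vanishes for $t$ near $0$ and $1$. Take coordinates $(x_1,y_1,\dots,x_n,y_n)$ in the Darboux ball in which the segment is the $x_1$-axis. Replace the segment by the graph
\[
x_2=\varepsilon\,k(t)\,b(x_1)\cos(Kx_1),\qquad y_2=l(t)\,b(x_1)\sin(Kx_1).
\]
Here $b$ is a bump function, $\varepsilon$ is small, and $k\in C_c^\infty(0,1)$ equals $1$ on the support of $\alpha$. This changes the swept area by
\[
\pm\int x_2\,dy_2=\pm\varepsilon\,k(t)\,l(t)\Big(\tfrac K2\int b^2+O(1)\Big).
\]
A suitable constant multiple $l$ of $\alpha$ therefore cancels $\alpha$. For large $K$ the function $l$ is small, so the graph stays in the ball. The new family is homotopic to the old one relative to the boundary, so we can carry $\Phi_t$ along.

Let $\partial_s$ be a non-vanishing tangent field of $\Sigma$. The non-vanishing sections $\Phi_t(\partial_s)$ and $\partial_s\beta_t$ agree for $t=0,1$ and near the ends of $\Sigma$. They are homotopic relative to this set, because $\pi_2(S^{2n-1})=0$. The symplectic group acts transitively on non-zero vectors, so we can deform $\Phi_t$ until $\Phi_t|_{T\Sigma}=d\beta_t$.

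Extend $\beta_t$ to embeddings $F_t$ of a tubular neighborhood of $\Sigma$ with differential $\Phi_t$ along $\Sigma$. Choose them equal to the given embeddings for $t=0,1$ and near the ends. The forms $F_t^*\omega$ agree with the standard form at the points of $\Sigma$. Apply Moser's argument with parameter $t$, using the primitive given by radial contraction of the tube. On a smaller tube it makes every $F_t$ symplectic, and it changes nothing for $t=0,1$ or near the ends.

Each component of the tube is contractible. So the velocity of $F_t$ has a Hamiltonian $G_t$ there, which is constant near each end. Up to sign, the difference of the two constants is the time derivative of the swept area, and so it is zero. We may thus take $G_t=0$ near both ends. Multiply $G_t$ by a cutoff function supported in the image of the tube and equal to $1$ near the moving part of $\beta_t(\Sigma)$. The result is a compactly supported Hamiltonian on $X$ whose flow $\theta_t$ satisfies $\theta_t\circ F_0=F_t$ near $\Sigma$.
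\end{proof}

\begin{thebibliography}{BSWX}

\bibitem[Ar]{Ar} V. I. Arnol'd, \emph{Sur une propri\'et\'e topologique des applications globalement canoniques de la m\'ecanique classique}, C. R. Acad. Sci. Paris 261 (1965), 3719--3722.

\bibitem[BSWX]{BSWX} S. Bai, E. Shelukhin, Y. Wang and G. Xu, \emph{A proof of the Arnold--Givental conjecture}, arXiv:2608.27242.

\bibitem[BC]{BC} P. Biran and O. Cornea, \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. 13 (2009), 2881--2989.

\bibitem[BK]{BK} K. Blakey and R. Krutowski, \emph{On the strong Arnold conjecture for Grassmannians}, arXiv:2611.09694.

\bibitem[BHS]{BHS} L. Buhovsky, V. Humili\`ere and S. Seyfaddini, \emph{A $C^0$ counterexample to the Arnold conjecture}, Invent. Math. 213 (2018), 759--809.

\bibitem[Fl1]{Fl1} A. Floer, \emph{Witten's complex and infinite-dimensional Morse theory}, J. Differential Geom. 30 (1989), 207--221.

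\bibitem[Fl2]{Fl2} A. Floer, \emph{Cuplength estimates on Lagrangian intersections}, Comm. Pure Appl. Math. 42 (1989), 335--356.

\bibitem[Fl3]{Fl3} A. Floer, \emph{Symplectic fixed points and holomorphic spheres}, Comm. Math. Phys. 120 (1989), 575--611.

\bibitem[Gin]{Gin} V. L. Ginzburg, \emph{The Conley conjecture}, Ann. of Math. 172 (2010), 1127--1180.

\bibitem[GG]{GG} V. L. Ginzburg and B. Z. G\"urel, \emph{Action and index spectra and periodic orbits in Hamiltonian dynamics}, Geom. Topol. 13 (2009), 2745--2805.

\bibitem[Gi]{Gi} A. B. Givental, \emph{Nonlinear generalization of the Maslov index}, in: Theory of singularities and its applications, Adv. Soviet Math. 1, Amer. Math. Soc., 1990, 71--103.

\bibitem[Go1]{Go1} W. Gong, \emph{Lagrangian intersections and a conjecture of Arnol'd}, arXiv:2111.15442.

\bibitem[Go2]{Go2} W. Gong, \emph{Two degenerate intersections of Clifford tori in $S^2\times S^2$ and $\C P^2$}, arXiv:2610.02965.

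\bibitem[Ho]{Ho} H. Hofer, \emph{Lusternik--Schnirelman-theory for Lagrangian intersections}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988), 465--499.

\bibitem[Ji]{Ji} H. Jiao, \emph{A smooth Hamiltonian diffeomorphism with two fixed points on $S^2\times S^2$}, arXiv:2609.33626.

\bibitem[JY]{JY} H. Jiao and H. Yuan, \emph{Hamiltonian diffeomorphisms with one or two fixed points}, arXiv:2612.09909.

\bibitem[LO]{LO} H. V. L\^e and K. Ono, \emph{Cup-length estimates for symplectic fixed points}, in: Contact and symplectic geometry (Cambridge, 1994), Cambridge Univ. Press, 1996, 268--295.

\bibitem[LZ]{LZ} R. Leclercq and F. Zapolsky, \emph{Spectral invariants for monotone Lagrangians}, J. Topol. Anal. 10 (2018), 627--700.

\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Symmetric products of an algebraic curve}, Topology 1 (1962), 319--343.

\bibitem[MW]{MW} J. Mawhin and M. Willem, \emph{Critical point theory and Hamiltonian systems}, Springer, 1989.

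\bibitem[Oh]{Oh} Y.-G. Oh, \emph{Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings}, Internat. Math. Res. Notices (1996), 305--346.

\bibitem[OAI]{OAI} OpenAI, \emph{Three fixed points on the symplectic quadric threefold}, preprint, 2026, github.com/openai/math.

\bibitem[Po]{Po} M. Po\'zniak, \emph{Floer homology, Novikov rings and clean intersections}, in: Northern California Symplectic Geometry Seminar, Amer. Math. Soc., 1999, 119--181.

\bibitem[Sc]{Sc} M. Schwarz, \emph{A quantum cup-length estimate for symplectic fixed points}, Invent. Math. 133 (1998), 353--397.

\bibitem[Ta]{Ta} F. Takens, \emph{The minimal number of critical points of a function on a compact manifold and the Lusternik--Schnirelman category}, Invent. Math. 6 (1968), 197--244.

\bibitem[Vi]{Vi} C. Viterbo, \emph{Intersection de sous-vari\'et\'es lagrangiennes, fonctionnelles d'action et indice des syst\`emes hamiltoniens}, Bull. Soc. Math. France 115 (1987), 361--390.

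\end{thebibliography}

\end{document}
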